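\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Ht}{\mathrm{Ht}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}

\title{Exponential lower bounds on heights of odd degree points\\ of hyperelliptic curves over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the size of the smallest rational point on a typical soluble curve $z^2=f(x,y)$, where $f$ is a binary quartic form whose coefficients are polynomials of degree $4$ over $\F_p$ and $p\to\infty$. Its coordinates have degree $p^{1+o(1)}$, the largest order that the Birch and Swinnerton-Dyer formula permits. In every genus $g$, and for coefficients of even degree $d$ with $4\leq d\leq p^c$, we show that a typical hyperelliptic curve has no point of small odd degree and height less than $p^c$. Here $c>0$ depends only on $g$.
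\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Results}

Fix $g\geq1$. A binary form $f=f_0x^{2g+2}+\dots+f_{2g+2}y^{2g+2}$ of nonzero discriminant over a global field defines a curve of genus $g$,
\[ X_f\colon z^2=f(x,y). \]
Laga and Thorne \cite{LT} ask how large its points of odd degree must be. For $100\%$ of forms over $\Z$, they prove that a point of odd degree $m\leq 2g-1$ has logarithmic height at least $m^{-1}(1+\frac1{2g+2}-\epsilon)\log\Ht(f)$. Bounds of the same shape for Jacobians are proved in \cite{LB2,LT1,LT2}.

The truth is expected to be exponentially larger. The Birch and Swinnerton-Dyer formula makes the product of the regulator and the order of the Tate--Shafarevich group roughly a power of $\Ht(f)$, and the second factor should usually be small. So the \emph{logarithmic} height of the smallest point should be a power of $\Ht(f)$. Lang \cite{Lang} conjectured an upper bound of this kind for elliptic curves, and Le Boudec \cite{LB1} conjectured a matching lower bound for almost all quadratic twists. The difficulty is to separate the two factors, as in Gauss's problem on class numbers of real quadratic fields. It persists over function fields, where the estimates of \cite{HP} concern the product. Proofs of Vojta's conjecture have recently been announced (see \cite[\S1.4]{Tur} and \cite{GHX}). However, the error term in Vojta's inequality is $\epsilon$ times the height of the point, so applied to this family it only sees heights of size $O(\log\Ht(f))$.

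We prove exponential bounds over $K=\F_p(t)$ for large primes $p$. For even $d\geq4$, let $\mathcal F(p,d)$ be the set of forms of nonzero discriminant with $f_i\in\F_p[t]$ of degree at most $d$. Almost all of them have $\Ht(f)=p^d$. Normalize the Weil height $h$ on $\P^1(\bar K)$ so that $h(\alpha)$ is the degree of $\alpha$ when $\alpha\in K$. The usual logarithmic height is $h\log p$, so the bound of \cite{LT} corresponds to $h\gg d$.

When $g=1$, the first even degree for which the total space of $X_f$ is not a rational surface is $d=4$. There we find the true order of magnitude.

\begin{theorem}\label{thm1}
Let $g=1$ and $\epsilon>0$. As $p\to\infty$, a positive proportion of $f\in\mathcal F(p,4)$ have $X_f(K)\neq\varnothing$. For $100\%$ of these,
\[ p^{1-\epsilon}\leq\min_{(x:y:z)\in X_f(K)}h((x:y))\leq 2^{17}p. \]
\end{theorem}

Thus the smallest point has logarithmic height $\Ht(f)^{1/4+o(1)}$. We also show that half of the Jacobians in this family have rank $1$, with a generator of canonical height $p^{1+o(1)}$; see Theorem \ref{thmK3}. We know of no earlier family of elliptic curves of generic rank $0$ in which the typical size of a generator has been determined.

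Our second theorem holds in all genera and is uniform in $d$.

\begin{theorem}\label{thm2}
For each $g\geq1$ there is $c>0$ with the following property. Let $d\geq4$ be even and let $p\geq d^{1/c}$ be prime. For all but a proportion $p^{-1/10}$ of $f\in\mathcal F(p,d)$, every point $(x:y:z)\in X_f(\bar K)$ of odd degree $m\leq p^c$ satisfies
\[ m\cdot h((x:y))\geq p^c. \]
\end{theorem}

This follows from Theorem \ref{thmcount}, which also applies to the nonzero points of the Jacobian over $\bar\F_p(t)$.

We do not improve the bound of \cite{LT} over $\Q$, and we do not treat fixed $p$. The exponent in Theorem \ref{thm2} is smaller than the expected one, $g(d/2-1)$. For $g\geq2$, the existence of odd degree points on a positive proportion of the curves remains conjectural.

\subsection{Methods}

A point of $X_f$ is a curve on the double cover $S_f$ of $\P^1\times\P^1$ branched along $f=0$.

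In Theorem \ref{thm1}, $S_f$ is a K3 surface. The Artin--Tate formula expresses a special value of its zeta function, an integer of size $O(p)$, as essentially the height of the generator times a square. Few integers have a large square factor. It is therefore enough to show that the special value equals a given integer with probability $O(p^{-1+\epsilon})$. Equidistribution of Frobenius does not give this precision. Instead we use the canonical lift, in the form of Taelman's theorem \cite{Tae}, to attach to $S_f$ an integral orbit of an orthogonal group. We then bound the number of orbits with given invariants by a product of local densities. Such products were used for elliptic curves by Gekeler \cite{Gek} and for abelian varieties in \cite{AAGG}. We need them precisely when the discriminant has a large square factor, and there we control them by the results of \cite{AA,CGH} on maps whose fibres have rational singularities.

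For Theorem \ref{thm2}, we bound the degree and the dimension of the locus of $f$ admitting a divisor class of height at most $h$. Treating the coefficients of the divisor as unknowns would give a degree exponential in $h$. We show instead that the divisor satisfies a differential equation with only $O(d)$ parameters, which gives degree $h^{O(d)}$. The equation is an explicit form of the one introduced by Manin \cite{Man}. (Over $\mathbb C$, degrees of Hodge loci have been estimated by Urbanik \cite{Urb}.) We then show that the locus has codimension $\gg d$. This argument starts from the infinitesimal method of Green \cite{Gre} and Voisin \cite{Voi}. First order information is not sufficient here, so we differentiate a second time.

\subsection{Organization}

In \S\ref{s2} we express heights as intersection numbers on $S_f$. In \S\ref{s3} we derive the differential equation and the degree bound, and in \S\ref{s4} the codimension bound. In \S\ref{s5}, which is independent of \S\S\ref{s3}--\ref{s4}, we count K3 surfaces with a given zeta function. The main theorems are proved in \S\ref{s6}.

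\section{Hyperelliptic surfaces and heights}\label{s2}

Put $n=2g+2$ and $d=2e$. In \S\S\ref{s2}--\ref{s4}, $k$ is an algebraically closed field of characteristic $p>\max(d,n)$, and implied constants depend only on $g$.

\subsection{Basic definitions}

Let $Y=\P^1\times\P^1$, with affine coordinates $t,x$. Write $\mathcal P(a,m)=H^0(Y,\cO(a,m))$ for the polynomials of degree at most $a$ in $t$ and at most $m$ in $x$. We regard $f$ as a point of the affine space $\mathcal P(d,n)$, of dimension $N=(d+1)(n+1)$.

The discriminant of $f$ with respect to $x$ is a section of $\cO((2n-2)d)$ on the $t$-line. Call $f$ \emph{regular} if it is nonzero with only simple zeros. The $1$-jet of $f$ at a given $t$ is arbitrary, so a multiple zero at that point is a condition of codimension $2$. Hence regular forms exist, and the others lie on a hypersurface of degree $O(d^2)$.

Let $f$ be regular. Each fibre of $f$ has at most one multiple root, which is double, and $f_t\neq0$ there. So the curve $f=0$ is smooth, and it is irreducible because it is ample. Let $\pi\colon S=S_f\to Y$ be the smooth double cover $z^2=f$, with involution $\iota$ and ramification curve $R$. The fibres of $t\colon S\to\P^1$ are integral, and the generic fibre is $X_f$. Let $F$ and $H$ be the classes of the fibres of $t$ and of $x$. Then
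\[ F\cdot H=2,\qquad R\sim eF+(g+1)H,\qquad K_S\sim(e-2)F+(g-1)H,\qquad H^1(S,\cO_S)=0. \]

A divisor $D$ on $S$ has \emph{bidegree} $(a,m)=(D\cdot H,D\cdot F)$. If $D$ is the closure of a closed point of $X_f$, then $m$ is the degree of the point and $a=m\cdot h(x)$. Since $(D+\iota D)^2=4am$, we have an integer
\begin{equation}\label{eqq}
q(D):=-\tfrac14(D-\iota D)^2=D\cdot\iota D-am=am-D^2 .
\end{equation}
This defines a quadratic form on
\[ \mathcal M_f=\Pic(S)/\langle F,H\rangle=\Pic(X_{f,k(t)})/\Z H . \]
The $k(t)$-points of the Jacobian form a subgroup of $\mathcal M_f$. On it $q(D)=-D^2$ is, up to normalization, the canonical height. Let $\mu(f)$ be the infimum of $q$ on the nonzero elements of $\mathcal M_f$.

\subsection{Split curves}

A \emph{split curve} is a prime divisor $D$ with $D\neq\iota D$. It maps birationally to its image in $Y$. Every other prime divisor is either $R$ or a pullback from $Y$.

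\begin{lemma}\label{lemq}
Let $D$ be an effective divisor of bidegree $(a,m)$.
\begin{enumerate}
\item If $D$ and $\iota D$ have no common component, then $q(D)\geq em+(g+1-m)a$.
\item If $D$ is prime, then $q(D)\leq am+(g-1)a+(e-2)m+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
A local equation $s$ of $D$ satisfies $\iota^*s\equiv s \pmod z$, so $D\cdot\iota D\geq D\cdot R$. This gives (1). Part (2) follows from $D^2+K_S\cdot D\geq-2$.
\end{proof}

\begin{lemma}\label{lemred}
\begin{enumerate}
\item A split curve with $m$ odd or $m\leq2g$ has nonzero class in $\mathcal M_f$.
\item If $\alpha\in\mathcal M_f$ is nonzero, then $q(\alpha)>0$, and there is a split curve with $m\leq g+1$ and $a\ll q(\alpha)+d$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $X_f$ the class $H$ has degree $2$, and all members of $|jH|$ are $\iota$-invariant for $j\leq g$. This proves (1).

By Riemann--Roch on $X_f$, the class $\alpha$ has an effective horizontal representative $D$ with $1\leq m\leq g+1$. Take $m$ minimal. Then $D$ and $\iota D$ have no common component. Lemma \ref{lemq}(1) gives $q(\alpha)>0$, and also $a\leq q(\alpha)$ if $m\leq g$.

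Suppose $m=g+1$. Let $E=D+jF$, of bidegree $(a',g+1)$, where $a'=a+2j$. By \eqref{eqq},
\[ \chi(\cO_S(E))=\chi(\cO_S)+a'-\tfrac12\bigl(q(\alpha)+(e-2)(g+1)\bigr). \]
Since $\chi(\cO_S)\geq1$, we can choose $j\in\Z$ so that this is positive and $a'\ll q(\alpha)+d$. The divisor $\iota(K_S-E)$ has class $\alpha$ and degree $g-3$ on $X_f$, so by minimality it is not equivalent to an effective divisor. Hence $E$ is, and we replace $D$ by the horizontal part of a member of $|E|$. In both cases any component of $D$ is the required split curve.
\end{proof}

\section{A differential equation for divisors}\label{s3}

\subsection{Construction of the equation}

Let $f$ be regular and let $K'/k(t)$ be finite and separable. A prime denotes $d/dt$. Call a divisor $D=\sum_{i=1}^m(x_i,z_i)$ on $X_f$, with $x_i,z_i\in K'$, \emph{simple} if the $x_i$ are distinct and the $z_i$ are nonzero. Say that a simple divisor has \emph{curvature} $w\in\mathcal P(3e,3g+2)$ if there are $A,B\in K'[x]$, of degrees at most $g-1$ and $g+1$ respectively, such that
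\begin{equation}\label{eqeta}
\eta=\frac1z\Bigl(\sum_iz_i\frac{d(x-x_i)}{x-x_i}+A\,dx+B\,dt\Bigr)\qquad\text{satisfies}\qquad d\eta=\frac{w\,dt\wedge dx}{z^3}.
\end{equation}
The space containing $w$ does not depend on the height of $D$.

\begin{lemma}\label{lemcurv}
\begin{enumerate}
\item Let $D$ be a split curve of bidegree $(a,m)$ whose image $\Gamma\colon U=0$ is not the line $x=\infty$. Then $zU_x=G_1$ on $D$ for some $G_1\in\mathcal P(a+e,m+g-1)$, and the generic fibre of $D$ has a curvature.
\item A curvature of a simple divisor is also a curvature of every linearly equivalent simple divisor.
\end{enumerate}
\end{lemma}
\begin{proof}
Regular forms on the normalization of $\Gamma$ are sections of the dualizing sheaf $\omega_\Gamma$. So $z\,dt$ is a section of $\omega_\Gamma(e+2,g+1)$. The residue map $G\mapsto G\,dt/U_x$ gives an exact sequence
\[ 0\to\cO_Y(e,g-1)\to\cO_Y(a+e,m+g-1)\to\omega_\Gamma(e+2,g+1)\to0 . \]
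The first term has no $H^1$, so $G_1$ exists. The same argument for $z\,dx$ gives $G_2\in\mathcal P(a+e-2,m+g+1)$ with $G_2=zU_t$ on $D$.

Put $\eta=(G_1\,dx+G_2\,dt)/(zU)$. By partial fractions it has the shape \eqref{eqeta}. Its derivative is $w\,dt\wedge dx/z^3$, where
\[ w=f\,\partial_t(G_1/U)-f\,\partial_x(G_2/U)-(f_tG_1-f_xG_2)/(2U). \]
At the generic point of $D$, the map $\pi$ is \'etale and $\eta-dU/U$ is regular. So $w$ has no pole along $\Gamma$. It is therefore a polynomial, and the formula bounds its degrees.

For (2), let $\varphi$ have divisor $D_1-D$, with $D$ and $D_1$ simple. Add $d\log(\varphi/\iota^*\varphi)$ to $\eta$. This leaves $d\eta$ unchanged and replaces the polar terms of $D$ by those of $D_1$. Writing $\varphi=u+vz$ with $u,v\in K'(x)$, we have
\[ z\,d\log(\varphi/\iota^*\varphi)=\frac{2f(u\,dv-v\,du)+uv\,df}{u^2-fv^2}. \]
This is regular at the roots of $f$, where $\varphi$ is a unit. Since $\varphi$ is also a unit above $x=\infty$, the coefficients of $dx$ and $dt$ are $O(x^{g-1})$ and $O(x^{g+1})$ there. So the new form has the required shape.
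\end{proof}

By a \emph{system} we mean an equation $\Psi\,\mathbf y'=\Phi$ for a vector $\mathbf y$. Here $\Psi$ and the entries of $\Phi$ are integer polynomials in $\mathbf y$ and in the coefficients of $f,f_t,w$ with respect to $x$.

\begin{proposition}\label{propode}
There are an integer $C_1\geq1$ and a finite list of systems, depending only on $g$, with the following property. Let $h\geq d$ be an integer and put $b=C_1h$. Let $f$ be regular with $\mu(f)\leq h$ and with $f_0$ not a square in $k[t]$. Then there are $w\in\mathcal P(3e,3g+2)$ and a vector $\mathbf y=(x_1,z_1,\dots)$ over a finite separable extension of $k(t)$ such that:
\begin{enumerate}
\item $\mathbf y$ solves one of the systems, with $\Psi\neq0$, and $z_1^2=f(t,x_1)$;
\item $U(t,x_1)=0$ for an irreducible $U\in\mathcal P(b,m_1)$ of degree exactly $m_1\leq2g$ in $x$;
\item $V_1(t,x_1)=z_1V_2(t,x_1)$ for some $V_1,V_2\in\mathcal P(b,m_1-1)$ with $V_2\neq0$.
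\end{enumerate}
\end{proposition}
\begin{proof}
We first find a simple divisor $\sum_{i=1}^m(x_i,z_i)$ that has a curvature and satisfies two conditions:
\begin{itemize}
\item $m\leq g+1$, and $x_{g+1}\in k$ if $m=g+1$;
\item $(x_1,z_1)$ lies on a split curve of bidegree $(O(h),m_1)$ with $m_1\leq 2g$.
\end{itemize}
Lemma \ref{lemred} gives a split curve $D$ with $m\leq g+1$ and $a\ll h$. It does not lie over $x=\infty$, as $f_0$ is not a square. If $m\leq g$, its generic fibre will do. If $f(t,x_0)$ is a square for some $x_0\in k$, we may use a section over $x=x_0$. So assume that $m=g+1$ and that there is no such $x_0$.

Let $U_0=0$ be the image of $D$. Write $z=V$ on $D$, with $V\in k(t)[x]$ of degree at most $g$. By Lemma \ref{lemcurv}(1) and Cramer's rule, the coefficients of $V$ have height $O(h)$. The function $\varphi=(z+V)/U_0$ has polar divisor $D$ and is separable, and together with $x$ it generates the function field of $X_f$. So all but finitely many of its fibres are simple. Choose $x_0\in k$ such that $P_0=(x_0,\sqrt{f(t,x_0)})$ lies in a simple fibre $P_0+D_+$. This fibre has a curvature by Lemma \ref{lemcurv}(2). Its $x$-coordinates are roots of the nonzero polynomial $(\varphi(P_0)U_0-V)^2-f$, so they have height $O(h)$.

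The sum of $D_+$ and its conjugate over $k(t)$ has degree $2g$ and class $2[D]$, which is nonzero by Lemma \ref{lemred}. So it has a split component. This component contains a point of $D_+$, which we label $(x_1,z_1)$. Thus $P_0+D_+$ is the divisor we wanted.

Now (2) holds. Part (3) follows from Lemma \ref{lemcurv}(1): reduce $G_1$ modulo $U$, after multiplying by a bounded power of the leading coefficient of $U$.

For (1), put
\[ \beta_t(x,u)=\frac{f(x)f_t(u)-f_t(x)f(u)}{x-u},\qquad \beta_x(x,u)=\frac{f(x)f_x(u)-f_x(x)f(u)}{x-u}. \]
Using $2z_iz_i'=f_t(x_i)+f_x(x_i)x_i'$, equation \eqref{eqeta} becomes
\begin{equation}\label{eqode}
\sum_i\frac{\beta_t(x,x_i)+x_i'\,\beta_x(x,x_i)}{z_i}+2fA_t-f_tA-2fB_x+f_xB=2w .
\end{equation}
Regard this as a linear system for the $x_i'$ with $i\leq g$ and for the coefficients of $A_t$ and $B$. Recall that $x_{g+1}'=0$.

We claim that the solution is unique. Take a solution $(\xi_i,\tilde A,\tilde B)$ of the homogeneous system and evaluate at a root $\omega$ of $f$. We obtain
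\[ f_x(\omega)\Bigl(\tilde B(\omega)-\sum_{i\leq g}\frac{\xi_iz_i}{\omega-x_i}\Bigr)=0. \]
The rational function in brackets has numerator of degree at most $2g+1$ and has $2g+2$ zeros. Hence $\tilde B=0$ and all $\xi_i=0$, and then $\tilde A=0$.

Let $\mathbf y$ consist of the $x_i$, the $z_i$ and the coefficients of $A$. Cramer's rule, applied to a nonzero maximal minor of \eqref{eqode}, gives a system for $\mathbf y$ with $\Psi\neq0$. It depends only on $g$, $m$ and the choice of minor.
\end{proof}

\subsection{The degree bound}

\begin{proposition}\label{propdeg}
There is $C_2=C_2(g)$ such that the following holds for integers $h$ with $d\leq h\leq p/C_2$. The forms in Proposition \ref{propode} lie in a union of irreducible closed subvarieties $Z\subset\mathcal P(d,n)$ with $\sum\deg Z\leq h^{O(d)}$. For each $Z$, the geometric generic point is regular and its surface carries a divisor $D$ with $0<q(D)<p$.
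\end{proposition}
\begin{proof}
Fix a system and an integer $1\leq m_1\leq2g$. Put $\nu_0=12gb+1$ and $\nu=2g\nu_0+b$. We may assume $\nu<p$.

Consider the affine space of tuples $(f,w,t_0,\mathbf y_0)$, of dimension $O(d)$. Let $\Psi_0$ be the value of $\Psi$ at $(t_0,\mathbf y_0)$. Differentiating the system gives $\mathbf y^{(j)}=\Phi_j/\Psi^{2j-1}$, where $\Phi_j$ has total degree $O(dj)$ in $t$, $\mathbf y$ and the coefficients of $f,w$. Substitute $t=\theta(\sigma):=t_0+\Psi_0^2\sigma$. Where $\Psi_0\neq0$, the Taylor polynomial of the solution with initial value $\mathbf y_0$ is
\[ \mathbf y_0+\sum_{1\leq j<\nu}\Psi_0\,\Phi_j(t_0,\mathbf y_0)\,\sigma^j/j!. \]
Call its first two entries $\xi(\sigma),\zeta(\sigma)$. For a polynomial $G(t,x)$, let $\ord G$ be the order of $G(\theta,\xi)$ at $\sigma=0$. We use the following fact.

\smallskip
$(*)$ Suppose $\Psi_0\neq0$. Let $U\in\mathcal P(b,2g)$ be irreducible of positive degree in $x$, and let $G\in\mathcal P(3b,6g)$. If both have order at least $\nu_0$, then $U$ divides $G$.
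\smallskip

Indeed, their resultant in $x$ has degree less than $\nu_0$ and vanishes to order at least $\nu_0$ at $t_0$.

Let $\mathcal Q$ be the set of tuples with $\Psi_0\neq0$ and $f$ regular such that:
\begin{enumerate}
\item[(i)] $\zeta^2\equiv f(\theta,\xi)\pmod{\sigma^\nu}$;
\item[(ii)] some nonzero $U\in\mathcal P(b,m_1)$ has $\ord U\geq\nu$;
\item[(iii)] some nonzero pair $(V_1,V_2)\in\mathcal P(b,m_1-1)^2$ has $V_1(\theta,\xi)\equiv\zeta V_2(\theta,\xi)\pmod{\sigma^\nu}$;
\item[(iv)] no nonzero element of $\mathcal P(b,m_1-1)$ has order at least $\nu_0$.
\end{enumerate}
Every form in Proposition \ref{propode} is in the projection of one of these sets. To see this, expand $\mathbf y$ at an unramified place where it is regular and $\Psi$ does not vanish. Condition (iv) follows from $(*)$.

Conversely, take a point of $\mathcal Q$ over any algebraically closed extension of $k$. The factors of $U$ not involving $x$ have total order at most $b$. So some irreducible factor $U_1$ involving $x$ has order at least $\nu_0$. By (iv), $U_1$ has degree $m_1$ in $x$, and $V_2\neq0$. By $(*)$, $U_1$ divides $V_1^2-fV_2^2$. It divides neither $V_2$ nor the irreducible polynomial $f$. So the curve $U_1=0$ is the image of a split curve $D$. Lemmas \ref{lemq} and \ref{lemred} give $0<q(D)\ll h$, and hence $q(D)<p$ if $C_2$ is large.

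Condition (iv) is open. Conditions (i)--(iii) are given by the vanishing of minors of size $O(h)$ whose entries have degree $O(dh)$, so by equations of degree $O(h^3)$. By B\'ezout's inequality \cite{Hei}, the components of a subset of $\A^s$ defined by equations of degree at most $\Delta$ have total degree at most $\Delta^s$. Linear projection does not increase degrees. We take for the $Z$ the closures of the projections of the components of the sets $\mathcal Q$.
\end{proof}

\section{The codimension of the Noether--Lefschetz locus}\label{s4}

In this section we prove the following.

\begin{proposition}\label{propcodim}
Let $Z\subset\mathcal P(d,n)$ be irreducible and closed. Suppose that its geometric generic point is regular and that the corresponding surface has a divisor $D$ with $p\nmid q(D)$. Then $Z$ has codimension at least $d/16$.
\end{proposition}

Let $E$ be a separable closure of $k(Z)$, and let $f$ be the generic point. In this section all spaces of polynomials are taken over $E$. The Picard scheme of $S=S_f$ is \'etale, so the class of $D$ is defined over $E$. Let $\kappa$ be the codimension of $Z$. Since $k$ is perfect, the subspace
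\[ W=\{\delta f:\delta\in\mathrm{Der}_k(E)\}\subset\mathcal P(d,n) \]
also has codimension $\kappa$. Here derivations act on coefficients.

\subsection{Periods of a divisor}

For $j=0,1,2$ put $M_j=\mathcal P\bigl((2j+1)e-2,\ (2j+1)(g+1)-2\bigr)$.

\begin{lemma}\label{lemperiods}
There are linear forms $\lambda_j\colon M_j\to E$ with $\lambda_0=0$ and $\lambda_2\neq0$ such that, for $j=0,1$:
\begin{enumerate}
\item[(a)] $\lambda_{j+1}(fG)=\lambda_j(G)$ for $G\in M_j$;
\item[(b)] $\lambda_{j+1}(fG_t-(j+\frac12)f_tG)=0$ for $G\in M_j+tM_j$, and likewise with $x$ in place of $t$;
\item[(c)] $\delta(\lambda_j(G))=\lambda_j(\delta G)-(j+\frac12)\lambda_{j+1}(G\,\delta f)$ for $G\in M_j$ and $\delta\in\mathrm{Der}_k(E)$.
\end{enumerate}
These relations hold for any choice of the coordinates $t,x$ over $k$.
\end{lemma}
\begin{proof}
Write a superscript $-$ for $\iota$-anti-invariant parts. As $p>3$, the inclusion $\Omega_S^\bullet(\log R)\to\Omega_S^\bullet(\log R)(3R)$ is a quasi-isomorphism: on the graded piece of pole order $i$, contraction with $z\partial_z$ is a homotopy from $-i$ to $0$. Moreover $\iota$ acts trivially on $\Omega_S^\bullet(\log R)/\Omega^\bullet_S$. Hence $H^2_{\mathrm{dR}}(S/E)^-$ is computed by the complex
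\[ \bigl(\pi_*\Omega_S^\bullet(\log R)(3R)\bigr)^-=\Omega_Y^\bullet(\log \pi(R))\otimes\mathcal L^3,\qquad\mathcal L=\cO(e,g+1). \]
We have $H^2(\mathcal L^3)=0$ and $H^1(\Omega_Y^1\otimes\mathcal L^3)=0$. Also $H^1(\mathcal L^3|_{\pi(R)})=0$, because this bundle has larger degree than the canonical bundle of $\pi(R)$. By the residue sequence, the middle term of the complex has no $H^1$. So $H^2_{\mathrm{dR}}(S/E)^-$ is spanned by the classes of the forms $G\,dt\wedge dx/z^5$ with $G\in M_2$.

Let $\alpha$ be the de Rham Chern class of $D-\iota D$. Using the cup product pairing, define
\[ \lambda_j(G)=\bigl\langle\alpha,\ [G\,dt\wedge dx/z^{2j+1}]\bigr\rangle . \]
As $\alpha$ lies in the first step of the Hodge filtration, it is orthogonal to regular $2$-forms, so $\lambda_0=0$. As $\langle\alpha,\alpha\rangle=-4q(D)\neq0$ in $E$, we have $\lambda_2\neq0$. Part (a) is clear. Part (b) says that $d(G\,dx/z^{2j+1})$ and $d(G\,dt/z^{2j+1})$ have class zero.

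For (c), recall that the Gauss--Manin connection is computed by lifting a form to the de Rham complex over $k$ and applying $d$ \cite{KO}. This applies equally to the complex with poles, and it differentiates $G/z^{2j+1}$ with $t,x$ held constant. The pairing is horizontal, and so is $\alpha$, since it lifts to an absolute Chern class.
\end{proof}

\begin{lemma}\label{lemmult}
Suppose $\kappa\leq d$. There is a nonzero $\psi\in\mathcal P(r,0)$, with $r\leq\kappa$, such that $W\cdot\mathcal P(a,0)\supset\psi\cdot\mathcal P(d+a-r,n)$ for all $a\geq\kappa$.
\end{lemma}
\begin{proof}
View $W$ as a space of sections of $\mathcal V=\cO_{\P^1}(d)^{n+1}$, and let $\mathcal G$ be the subsheaf it generates. Under a nonzero map from $\mathcal V$ to a line bundle, $H^0(\mathcal V)$ has image of dimension at least $d+1>\kappa$. So $\mathcal V/\mathcal G$ is torsion, of length $r$ say, and is killed by a form $\psi$ of degree $r$.

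The kernel of $W\otimes\cO\to\mathcal G$ is a sum of line bundles $\cO(-a_i)$ with $a_i\geq1$. It has rank $(n+1)d-\kappa$ and degree $r-(n+1)d$, so $\sum(a_i-1)=\kappa-r$. Thus $r\leq\kappa$ and $a_i\leq\kappa+1$. It follows that $W\otimes H^0(\cO(a))\to H^0(\mathcal G(a))$ is surjective for $a\geq\kappa$.
\end{proof}

\subsection{Proof of Proposition \ref{propcodim}}

Since $(e-1)/4\geq d/16$, it suffices to derive a contradiction from $4\kappa\leq e-2$. Choose the coordinate $t$ so that $\psi$ does not vanish at infinity.

By (c) with $j=0$, the form $\lambda_1$ kills $W\cdot M_0$. By Lemma \ref{lemmult}, it kills all multiples of $\psi$ in $M_1$. If $G\in M_1$ is divisible by $\psi^2$, then $\delta G$ is divisible by $\psi$, so (c) with $j=1$ gives $\lambda_2(G\cdot W)=0$. By Lemma \ref{lemmult} again, $\lambda_2$ kills all multiples of $\psi^3$ in $M_2$.

From now on we use only (a) and (b), so we may extend scalars to $\bar E$. Let $\phi(t)\neq0$ have least degree among the polynomials whose multiples in $M_2$ are killed by $\lambda_2$. Then $1\leq\deg\phi\leq3\kappa$, the lower bound holding because $\lambda_2\neq0$. Write $\phi=(t-t_0)^a\phi_1$ with $a\geq1$ and $\phi_1(t_0)\neq0$, and put $u=\phi/(t-t_0)$. Whenever $uG\in M_2$ we have
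\[ \lambda_2(uG)=\rho\bigl(G(t_0,x)\bigr), \]
where $\rho$ is a linear form on polynomials of degree at most $5g+3$. It is nonzero by the minimality of $\phi$.

Choose the coordinate $x$ so that $\bar f=f(t_0,x)$ has degree $n$. Apply (b), for $t$ and $j=1$, to $\phi\phi_1G(x)$. As $a<p$, we obtain $\rho(\bar fG)=0$ for $\deg G\leq3g+1$. Next apply (b), for $x$ and $j=1$, to $uG(x)$. We obtain $\rho(\bar f_xG)=0$ for $\deg G\leq3g+2$. So $\rho$ kills all multiples of $\gcd(\bar f,\bar f_x)$. Therefore $\bar f$ has a double root $x_0$, and $\rho$ is a nonzero multiple of evaluation at $x_0$.

Applying (b) to $u'$ with $j=0$, and using (a), gives
\[ \lambda_2(u'ff_t)=\lambda_1(u'f_t)=2\lambda_0(u'')=0. \]
Applying (b) to $uf_t$ with $j=1$ now gives $\lambda_2\bigl(u(ff_{tt}-\frac32f_t^2)\bigr)=0$. Hence $f_t(t_0,x_0)=0$, which contradicts the regularity of $f$. \qed

\section{K3 surfaces with a given zeta function}\label{s5}

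In this section $g=1$ and $d=4$, so that $S_f$ is a K3 surface for regular $f$. The classes $F,H$ span a copy of the lattice $U(2)$, which is primitive because $\mathcal M_f$ is torsion free by Lemma \ref{lemred}. A primitive embedding of $U(2)$ in the K3 lattice is unique up to isometry \cite[Chapter 14]{Huy}. Its orthogonal complement is
\[ \Lambda=U\oplus\Lambda',\qquad\Lambda'=U(2)\oplus E_8(-1)^2, \]
of rank $20$.

Let $f$ be regular over $\F_p$. Let $\gamma_f$ be Frobenius acting on the orthogonal complement of $F,H$ in $H^2(S_{f,\bar\F_p},\Q_2(1))$. It is an isometry, its characteristic polynomial is rational, and its eigenvalues have absolute value $1$. Call $f$ \emph{good} if it is regular, $S_f$ is ordinary, and $\gamma_f$ has distinct eigenvalues.

For a lattice $L$ of rank $2r+2$, let $\Or^-(L)$ be the scheme of isometries of determinant $-1$. The characteristic polynomial of such an isometry has the form
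\[ (T^2-1)\,T^r\,Q(T+T^{-1}), \]
with $Q$ monic of degree $r$. Its coefficients define a map $\mathbf c\colon\Or^-(L)\to\A^r$. For $\det\gamma_f=-1$ we write $Q_f$ for the polynomial of degree $9$ attached to $\gamma_f$ in this way. Our goal is the following bound.

\begin{theorem}\label{thmmass}
For every $\epsilon>0$ and every polynomial $Q$, the number of good $f\in\mathcal F(p,4)$ with $\det\gamma_f=-1$ and $Q_f=Q$ is $O_\epsilon(p^{16+\epsilon})$.
\end{theorem}

\subsection{Integral orbits}

We use the following theorem of Taelman \cite{Tae}, which builds on work of Nygaard and Yu. Fix an embedding $W(\bar\F_p)\to\mathbb C$. For an ordinary K3 surface $S/\F_p$, let $M$ be the second integral Betti cohomology of its canonical lift. It contains $\Pic(S_{\bar\F_p})$. There is an isometry $\gamma$ of $M[1/p]$ inducing Frobenius on $H^2(S_{\bar\F_p},\Z_\ell(1))$ for all $\ell\neq p$. Moreover
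\begin{equation}\label{eqslopes}
M\otimes\Z_p=M_{-1}\oplus M_0\oplus M_1,\qquad\gamma M_i=p^iM_i,\qquad M_{\pm1}\text{ of rank }1 .
\end{equation}
Finally, isomorphisms of ordinary K3 surfaces over $\F_p$ correspond bijectively to isometries of the lattices $M$ respecting $\gamma$ and the ample cone. The ample cone is a chamber for the $(-2)$-classes, so it is determined by $(M,\gamma)$ and any one ample class.

For $\ell\neq p$, put $\Omega_\ell=\Or^-(\Lambda)(\Z_\ell)$. Let $\Omega_p$ be the set of $\gamma\in\Or^-(\Lambda)(\Q_p)$ for which $\Lambda\otimes\Z_p$ has a decomposition \eqref{eqslopes}. Put $\Omega=\prod_\ell\Omega_\ell$. Let $V_Q=\mathbf c^{-1}(Q)$, and let $N(Q)$ be the number of $\SO(\Lambda)$-orbits on $V_Q(\Q)\cap\Omega$.

\begin{lemma}\label{lemorbits}
The number of forms in Theorem \ref{thmmass} is $O(p^7N(Q))$. If there is such a form, then $pQ$ has integer coefficients of size $O(p)$.
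\end{lemma}
\begin{proof}
The triple $(S_f,F,H)$ determines $f$ up to scalars and the action of $\mathrm{PGL}_2(\F_p)^2$, so it arises from at most $p^7$ forms. Since $F+H$ is ample, this triple is determined by $(M,\gamma,F,H)$. The triple $(M,F,H)$ is independent of $f$, and its automorphism group has finite index in $\Or(\Lambda)$. The restriction of $\gamma$ to $\Lambda$ lies in $V_Q(\Q)\cap\Omega$. This proves the first assertion. The second follows from \eqref{eqslopes} and the size of the eigenvalues.
\end{proof}

\subsection{Local densities}

Let $L$ be $\Lambda$ or $\Lambda'$. Fix an invariant volume form on $\Or^-(L)$ over $\Z[1/2]$. Suppose that $(T^2-1)T^rQ(T+T^{-1})$ has distinct roots. Dividing by the standard form on $\A^r$ then gives a volume form $\omega_Q$ on the smooth fibre $\mathbf c^{-1}(Q)$.

\begin{lemma}\label{lemfrs}
The $|\omega_Q|_\ell$-volume of $\mathbf c^{-1}(Q)\cap\Or^-(L)(\Z_\ell)$ is bounded independently of the prime $\ell$ and of such $Q\in\A^r(\Z_\ell)$.
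\end{lemma}
\begin{proof}
We first show that, in characteristic zero, $\mathbf c$ is flat and its fibres are reduced with rational singularities. Let $s$ be the semisimple part of a geometric point. The eigenvalues $1$ and $-1$ of $s$ have odd multiplicity, so its connected centralizer is $C=\SO_{2a+1}\times\SO_{2b+1}\times\prod\mathrm{GL}_{n_i}$. The map $(\tau,v)\mapsto \tau sv\tau^{-1}$ from $\SO(L)\times C$ to $\Or^-(L)$ is smooth where $v$ is unipotent. Multiplication of coprime monic polynomials is \'etale. So near these points, $\mathbf c(sv)$ is obtained from the adjoint quotient of $C$ by an \'etale map. The Cayley transform identifies this quotient locally with that of $\operatorname{Lie}C$. The latter is flat, and its fibre over $0$, the nilpotent cone, is reduced with rational singularities \cite{Kos,Hes}.

For a morphism of smooth varieties with these properties, the pushforward of a smooth compactly supported $\ell$-adic measure has continuous density \cite[Theorem 3.4]{AA}. For a model over $\Z$ and all large $\ell$, the fibres modulo $\ell^j$ have $O(\ell^{j\delta})$ points, uniformly in $\ell$, $j$ and the fibre, where $\delta$ is the relative dimension \cite[Theorem A]{CGH}. The volume in the lemma is the density of the pushforward at $Q$. The second result bounds it for large $\ell$, and the first bounds it for the remaining primes.
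\end{proof}

\begin{lemma}\label{lemp}
For $L=\Lambda$, the $|\omega_Q|_p$-volume of $V_Q(\Q_p)\cap\Omega_p$ is $O(p^9)$.
\end{lemma}
\begin{proof}
An element $\gamma\in\Omega_p$ determines its decomposition \eqref{eqslopes}. The two lines are isotropic and span a hyperbolic plane, whose complement is isometric to $\Lambda'\otimes\Z_p$. Such decompositions are the $\Z_p$-points of a fixed smooth scheme over $\Z[1/2]$, so they have volume $O(1)$. Given the decomposition, $\gamma$ is specified by an eigenvalue $u$ with $|u|_p=p$ and an element $\gamma_1\in\Or^-(\Lambda')(\Z_p)$. We use the measure $du/u$.

The Jacobian of this parametrization is $\det(1-\Ad\gamma)$ on $\mathfrak{so}_{20}/(\mathfrak{gl}_1\times\mathfrak{so}_{18})$. There $\Ad\gamma$ has $18$ eigenvalues of absolute value $p$ and $18$ of absolute value $p^{-1}$. So the Jacobian has absolute value $p^{18}$.

We have $Q(y)=(y-y_0)Q_1(y)$, where $y_0=u+u^{-1}$ and $Q_1=\mathbf c(\gamma_1)$. The map $(u,Q_1)\mapsto Q$ is injective, and its Jacobian has absolute value $|(u-u^{-1})Q_1(y_0)|_p=p^9$. So the volume is $O(p^{18-9})$ times the volume in Lemma \ref{lemfrs} for $\Lambda'$ and $Q_1$.
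\end{proof}

\subsection{Proof of Theorem \ref{thmmass}}

By Lemma \ref{lemorbits}, we must show that $N(Q)\ll_\epsilon p^{9+\epsilon}$ when $Q=Q_f$ for a good $f$.

The group $G=\SO(\Lambda)/\mu_2$ acts on $V_Q$ by conjugation, transitively on geometric points. The algebra $E=\Q[T]/(T^9Q(T+T^{-1}))$ is a product of CM fields. Let $E^+$ be its totally real subalgebra. The stabilizer of a rational point of $V_Q$ is the torus $Z=\ker(N_{E/E^+})$, of dimension $9$, and $Z(\R)$ is compact. Let $L(s)=\zeta_E(s)/\zeta_{E^+}(s)=\prod_\ell L_\ell(s)$. This is a product of nontrivial quadratic Hecke $L$-functions of conductor $p^{O(1)}$, so $L(1)\ll_\epsilon p^\epsilon$.

Fix an invariant volume form $\omega_G$ over $\Z[1/2]$, and put $\omega_Z=\omega_G/\omega_Q$. Write $\A^\infty$ for the finite adeles. Give $G(\A^\infty)$, $Z(\A^\infty)$ and $V_Q(\A^\infty)$ the measures
\[ \prod_\ell|\omega_G|_\ell,\qquad\prod_\ell L_\ell(1)|\omega_Z|_\ell,\qquad\prod_\ell L_\ell(1)^{-1}|\omega_Q|_\ell . \]
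Let $\mathcal K=\prod\mathcal K_\ell$, where $\mathcal K_\ell=G(\Z_\ell)$ for odd $\ell$ and $\mathcal K_2$ is the image of $\SO(\Lambda\otimes\Z_2)$. This group preserves $\Omega$. The image of $\SO(\Lambda)$ has finite index in $G(\Q)\cap\mathcal K$, so it suffices to count orbits of the latter group.

Those orbits lying in the $G(\Q)$-orbit of a point $\gamma$ inject into
\[ Z(\Q)\backslash\{\tau\in G(\A^\infty):\tau^{-1}\gamma \tau\in\Omega\}/\mathcal K . \]
Each group $Z(\Q)\cap \tau\mathcal K\tau^{-1}$ consists of roots of unity in $E$, and so has bounded order. Each double coset therefore has volume $\gg1$ in $Z(\Q)\backslash G(\A^\infty)$. By the Hasse norm theorem, a $G(\A^\infty)$-orbit contains at most $2^9$ rational orbits. Summing over orbits, we find
\begin{equation}\label{equnfold}
N(Q)\ll\vol\bigl(Z(\Q)\backslash Z(\A^\infty)\bigr)\cdot\vol\bigl(V_Q(\A^\infty)\cap\Omega\bigr).
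\end{equation}

The Tamagawa number of $Z$ is at most $2^9$ \cite{Ono}. So the first factor is $O(L(1)/\vol(Z(\R),\omega_Z))$. Let $1,-1,u_i^{\pm1}$ be the eigenvalues of $\gamma$, and put $y_i=u_i+u_i^{-1}$. With respect to $\bigwedge du_i/u_i$, the Jacobian of $\mathbf c\colon Z\gamma\to\A^9$ is, up to sign,
\[ J=\prod_{i<j}(y_i-y_j)\prod_i(u_i-u_i^{-1}). \]
The Jacobian of the conjugation map $G/Z\times Z\gamma\to\Or^-(\Lambda)$ is, up to a fixed constant,
\[ \det(1-\Ad\gamma\mid\operatorname{Lie}G/\operatorname{Lie}Z)=\pm2J^2. \]
So $\omega_Z$ is a fixed multiple of $\pm J^{-1}\bigwedge du_i/u_i$. Since $|u_i|=1$ we have $|J|\ll1$, and hence $\vol(Z(\R),\omega_Z)\gg1$. The first factor in \eqref{equnfold} is therefore $O_\epsilon(p^\epsilon)$.

Now consider the second factor. Suppose that $\ell\nmid2p$ and that the characteristic polynomial has distinct roots modulo $\ell$. Then $V_Q$ is smooth over $\Z_\ell$. By Lang's theorem $\#V_Q(\F_\ell)=\#G(\F_\ell)/\#Z(\F_\ell)$, and $\#Z(\F_\ell)=\ell^9L_\ell(1)^{-1}$. So the local factor is $\vol(\mathcal K_\ell)$, and the product of these is bounded. By Lemma \ref{lemorbits} there are $O(\log p/\log\log p)$ other primes $\ell\neq p$. Each contributes $O(1)$ by Lemma \ref{lemfrs}. The prime $p$ contributes $O(p^9)$ by Lemma \ref{lemp}. So the second factor is $O_\epsilon(p^{9+\epsilon})$. \qed

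\section{Height lower bounds for divisors}\label{s6}

\subsection{Curves of arbitrary genus}

For a regular $f\in\mathcal F(p,d)$, define $\mu(f)$ as in \S\ref{s2}, with $k=\bar\F_p$. Recall that $N=(d+1)(2g+3)$.

\begin{theorem}\label{thmcount}
There is $C=C(g)$ such that, for all even $d\geq4$ and all integers $h$ with $d\leq h\leq p/C$,
\[ \#\{f\in\mathcal F(p,d)\text{ regular}:\mu(f)\leq h\}\leq h^{Cd}\,p^{N-d/16}. \]
\end{theorem}
\begin{proof}
At most $2p^{N-d/2}$ forms have $f_0$ a square in $k[t]$. The others lie on the varieties $Z$ of Proposition \ref{propdeg}, which have codimension at least $d/16$ by Proposition \ref{propcodim}. An irreducible affine variety $Z$ over $\bar\F_p$ has at most $\deg Z\cdot p^{\dim Z}$ points with coordinates in $\F_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Since $p\geq4^{1/c}$, taking $c$ small makes $p$ as large as we wish in terms of $g$. There are $O(d^2p^{N-1})$ forms that are not regular.

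Suppose that $f$ is regular and that $X_f$ has a point of odd degree $m\leq p^c$ with $m\cdot h((x:y))<p^c$. Over $\bar\F_p$, its closure has a component of odd degree. This is a split curve, and both entries of its bidegree are at most $p^c$. Lemmas \ref{lemq} and \ref{lemred} give $\mu(f)\ll p^{2c}$. For small $c$, Theorem \ref{thmcount} bounds the number of such $f$ by $p^{N-d/32}\leq p^{N-1/8}$.
\end{proof}

\subsection{A density $1$ family}

We return to $g=1$ and $d=4$. Then $\#\mathcal F(p,4)\sim p^{25}$.

\begin{proposition}\label{propgood}
As $p\to\infty$, the good forms have density $1$, and those with $\det\gamma_f=-1$ have density $1/2$. The forms with $X_f(K)\neq\varnothing$ have positive lower density.
\end{proposition}
\begin{proof}
Consider the family of all smooth surfaces $S_f$, over an open subset of $\A^{25}_{\Z[1/2]}$. As base point take a general rational form subject to $f_0=(t^2-1)^2$. Its surface has a section $D_0$ over $x=\infty$, defined over $\Q$. Let $\mathcal G$ be the group of isometries of $H^2(\Z_2(1))$ fixing $F$ and $H$, and let $\Pi\subset\mathcal G$ be the geometric monodromy group in characteristic zero.

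The family has $25-7=18$ moduli. By the Torelli theorem, its period map to the $18$-dimensional arithmetic quotient attached to $\Lambda$ is dominant \cite[Chapters 6--7]{Huy}. So the topological monodromy group has finite index in $\Or(\Lambda)$, and $\Pi$ is open in $\mathcal G$. Keeping $f_0$ fixed, we can let the surface acquire a single node away from $x=\infty$. By the Picard--Lefschetz formula, $\Pi$ then contains a reflection fixing $D_0$.

Apply the Lang--Weil estimate to the finite covers defined by the monodromy modulo powers of $2$. It shows that, as $p\to\infty$, the Frobenius classes of the $\F_p$-points equidistribute in a coset of $\Pi$. This coset depends on $p$. It contains a Frobenius element of the base point, which fixes $D_0$. There are finitely many possible cosets, and in each of them half of the elements have determinant $-1$.

If $S_f$ is not ordinary, then $p$ divides the trace of Frobenius on $H^2$, so $\operatorname{tr}\gamma_f$ is an integer between $-20$ and $20$. The elements of $\mathcal G$ with such a trace on $\Lambda$, or with a repeated eigenvalue on $\Lambda$, form a closed set of measure zero. This proves the first two assertions.

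Each of our cosets contains an element of determinant $-1$ fixing $D_0$. Multiply it by a general element near the identity in the special orthogonal group of the $19$-dimensional space $\langle F,H,D_0\rangle^\perp$. The result has $1$ as a simple eigenvalue on $\Lambda$. All nearby elements have determinant $-1$, so they also fix a unique line in $\Lambda\otimes\Q_2$, and this line varies continuously. They therefore fix an integral class close to $D_0$, which has odd intersection number with $F$.

The Tate conjecture holds for ordinary K3 surfaces \cite{Nyg}. So for good $f$, the group $\Pic(S_f)\otimes\Z_2$ equals the Frobenius invariants of $H^2(\Z_2(1))$. Thus a positive proportion of the $X_f$ have a $K$-rational divisor of odd degree. They then have a divisor of degree $1$, and hence a point by Riemann--Roch.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

In the next statement, Picard groups are taken over $K$.

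\begin{theorem}\label{thmK3}
Let $\epsilon>0$ and let $p\to\infty$. For a set of $f\in\mathcal F(p,4)$ of density $1/2$, we have $\Pic(X_f)=\Z H$. For another set of density $1/2$, the group $\Pic(X_f)/\Z H$ is infinite cyclic, a generator $D$ satisfies
\[ p^{1-\epsilon}\leq q(D)\leq2^{17}p, \]
and $\#\Br(S_f)\leq2^{17}p^\epsilon$.
\end{theorem}
\begin{proof}
By Proposition \ref{propgood} we may assume that $f$ is good. The group $\Pic(X_f)/\Z H$ embeds in $\mathcal M_f$, so it is torsion free. If $\det\gamma_f=1$, then $1$ is not an eigenvalue of $\gamma_f$, and the group is trivial. If $\det\gamma_f=-1$, then $1$ is a simple eigenvalue, and the group is infinite cyclic by the Tate conjecture.

In the second case, $\Pic(S_f)$ has basis $F,H,D$ and discriminant $4q(D)$. The Artin--Tate formula \cite{Tate,Mil} states that the discriminant times $\#\Br(S_f)$ equals $p\prod(1-u)$, where $u$ runs over the eigenvalues of $\gamma_f$ other than $1$. This product is $2Q_f(2)$, so
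\begin{equation}\label{eqAT}
2\,q(D)\cdot\#\Br(S_f)=p\,Q_f(2)\leq2^{18}p .
\end{equation}
This gives the upper bound for $q(D)$.

By \cite{Tate,Mil}, $\#\Br(S_f)$ is a square or twice a square. So if $q(D)<p^{1-\epsilon}$, the positive integer $pQ_f(2)$ has the form $rs^2$ with $r<4p^{1-\epsilon}$. The number of such integers up to $2^{18}p$ is
\[ \ll\sum_{r<4p^{1-\epsilon}}\sqrt{p/r}\ll p^{1-\epsilon/2}. \]
By Lemma \ref{lemorbits}, each of them equals $pQ(2)$ for $O(p^8)$ of the polynomials $Q$ that occur. By Theorem \ref{thmmass}, each $Q$ arises from $O_\epsilon(p^{16+\epsilon/4})$ forms. So there are $O_\epsilon(p^{25-\epsilon/4})$ good forms with $q(D)<p^{1-\epsilon}$. For the remaining forms, \eqref{eqAT} bounds $\#\Br(S_f)$.
\end{proof}

A point $P=(x:y:z)\in X_f(K)$ has nonzero class, and Lemma \ref{lemq} gives $q(P)=h((x:y))+2$. Suppose that $f$ lies in one of the two sets of Theorem \ref{thmK3} and that $X_f$ has a point. Then $f$ lies in the second set, and the generator $D$ has odd degree. By Riemann--Roch, $D$ is itself represented by a point. So the least height of a point is exactly $q(D)-2$. Together with Proposition \ref{propgood}, this proves Theorem \ref{thm1}. \qed

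\end{document}
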